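\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\oK}{\overline{K}}
\newcommand{\oF}{\overline{\mathbb{F}}_q}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fE}{\mathfrak{E}}
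\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cl}{\mathrm{Cl}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\trdeg}{tr.deg}
\newcommand{\power}[2]{{#1 [\![ #2 ]\!]}}
\newcommand{\laurent}[2]{{#1 (\!( #2 )\!)}}

\begin{document}

\title[A Liouville inequality for Goss $L$-values]{A Liouville inequality
for values \\ of Goss $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 11J93; Secondary 11J82, 11M38}

\begin{abstract}
We bound from below the nonzero values of polynomials with algebraic
coefficients at special values of Goss $L$-functions over any curve.  Up to
one logarithm, the bound is linear in the degree and the genus of the field
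of coefficients.
\end{abstract}

\keywords{Goss $L$-functions, measures of algebraic independence, Mahler's
method, hyperderivatives}

\maketitle

\section{Introduction}

Fix finitely many values at positive integers of Goss $L$-functions of a
global function field.  We determine their transcendence degree, and we bound
from below the nonzero values that polynomials with algebraic coefficients
take on them.  The bound grows almost linearly with the degree and the genus
of the field of coefficients, however many $L$-values are involved.

We begin with notation.  Let $X$ be a smooth projective geometrically
connected curve of genus $g_X$ over a finite field $\FF_q$ of characteristic
$p$.  Let $K$ be its function field, $\infty$ a place of any degree
$d_\infty$, and $A$ the ring of functions regular away from $\infty$.  Let
$\KK$ be the completion of an algebraic closure of $K_\infty$, with
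$|a|=q^{\deg a}$ for $a\in A$, and let $\oK$ be the algebraic closure of $K$
in $\KK$.  We fix a sign function $\sgn$ on $K_\infty^\times$ and, as in
\cite[Ch.~8]{Goss}, a homomorphism $\fa\mapsto[\fa]$ from fractional ideals
to $\oK^\times$ such that $[aA]=a/\sgn(a)$.

Let $\fm$ be a proper nonzero ideal of $A$, and let $U\subseteq\ker(\sgn)$ be
an open subgroup of finite index in $K_\infty^\times$.  The ray class group
$\Cl$ is the group of fractional ideals prime to $\fm$, modulo the ideals
$aA$ with $a\equiv1 \pmod\fm$ and $a\in U$.  For $x\in K_\infty^\times$ we
let $\langle x\rangle\in\Cl$ be the class of $aA$, where $a\equiv1\pmod\fm$
and $a\in xU$.  Given a function $\varphi:\Cl\to\KK$ and $n\geq1$, we set
\[
  L(n,\varphi)=\sum_{\fa}\frac{\varphi(\fa)}{[\fa]^n},
\]
summed over the integral ideals prime to $\fm$.  We call $(n,\varphi)$
\emph{critical} if $\varphi(\langle x\rangle c)=\sgn(x)^{-n}\varphi(c)$ for
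all $x$ and $c$.  For characters $\chi:\Cl\to\oF^\times$ we have
$L(pn,\chi^p)=L(n,\chi)^p$, and we use the equivalence relation on pairs
generated by $(n,\chi)\sim(pn,\chi^p)$.

If a polynomial $P$ has coefficients in a finite extension $E$ of $K$, its
\emph{polar divisor} is the least effective divisor of $E$ bounding the poles
of all its coefficients.  The height $h(P)$ is the degree of this divisor
over $\FF_q$, divided by $[E:K]$.  Logarithms are taken to base $2$.

Lutes and Papanikolas \cite{LP} treated the case in which $A$ has class
number one, $d_\infty=1$, and $\fm$ is a prime of degree $d$.  They proved
that the values $L(1,\chi)$ of Dirichlet characters modulo $\fm$ generate a
field of transcendence degree $(q^d-1)(q-2)/(q-1)+1$ over $\oK$.  The
relations among zeta values were found by Chang and Yu \cite{CY} for
$\FF_q[\theta]$ and by Green and Ngo Dac \cite{GND} for elliptic curves, and
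Ye \cite{Ye} proved that Artin $L$-values over $\FF_q(\theta)$ are
transcendental.  These results are qualitative.  Our main result contains the
theorem of \cite{LP} and measures independence over all of $\oK$ with a
single constant.

\begin{theorem}\label{T:Main}
Let $\Sigma$ be a finite nonempty set of pairs $(n,\chi)$, with $n\geq1$ and
$\chi$ a character of $\Cl$, and let $\bx=(L(n,\chi))_{(n,\chi)\in\Sigma}$.
Let $r$ be the number of equivalence classes of noncritical pairs in
$\Sigma$, increased by $1$ if $\Sigma$ contains a critical pair.  Then
$\trdeg_{\oK}\oK(\bx)=r$, and there is a constant $C$ with the following
property.  Let $E\subseteq\oK$ be any finite extension of $K$, of separable
degree $\delta$ and genus $g$, and let $P$ be a polynomial over $E$ of total
degree at most $D$, where $D\geq1$.  If $P(\bx)\neq0$, then
\begin{equation}\label{E:Main}
  \log|P(\bx)|\geq-CD^r\Bigl(\delta h(P)
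  +D\log(2\delta D)\bigl(g+\delta\log(2D)\bigr)\Bigr).
\end{equation}
\end{theorem}

The genus can be eliminated, with the following consequences.

\begin{corollary}\label{C:Main}
Let $\bx$ be as in Theorem~\ref{T:Main}.
\begin{enumerate}
\item[(a)] For each $D$ there is a constant $C_D$ such that, if
$\deg P\leq D$, the coefficients of $P$ lie in a field of degree $\delta$
over $K$, and $P(\bx)\neq0$, then
\[
  \log|P(\bx)|\geq-C_D\,\delta\bigl(\delta h(P)+1\bigr)\log(2\delta).
\]
\item[(b)] For each $y\in\oK(\bx)\setminus\oK$ there is a constant $C_y$ such
that, if $P$ is a nonzero polynomial in one variable of degree at most $D$,
with coefficients in $A$ of degree at most $h$, then
\[
  \log|P(y)|\geq-C_y(h+1)D\log(2D).
\]
\end{enumerate}
\end{corollary}

For $E=K$ the bound \eqref{E:Main} has order $D^r(h(P)+D\log^2(2D))$.  Such a
measure applies to polynomials over $E$ by taking norms, but this produces a
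term $\delta^{r+1}h(P)$, and for $r=1$ it is quadratic in $D$ even when the
height is bounded.  By contrast, the exponent of $\delta$ in (a) does not
depend on $r$, and (b) is almost linear in $D$ for every $h\geq0$.  Apart
from the logarithm, (a) has the shape $\delta^2h$ conjectured by Waldschmidt
\cite[\S4]{Waldschmidt} for linear forms in complex logarithms.  The term
$D^r\delta h(P)$ in \eqref{E:Main} is optimal, and (b) is optimal up to the
factor $\log(2D)$ (see Example~\ref{X:sharp}).  We have not been able to
decide whether the logarithms, or the factor $D$ in the second term of
\eqref{E:Main}, can be removed.

Earlier quantitative results in characteristic $p$ include Bosser's bounds
for linear forms in Drinfeld logarithms \cite{Bosser} and the measures of
Becker and Denis for values of certain Mahler functions, which are surveyed
in \cite{Fernandes} and \cite[\S4.2.3]{Pellarin}.  For Mahler functions in
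characteristic zero, see Adamczewski and Faverjon \cite{AF}.  We use Denis's
idea \cite{Denis} of writing periods as values of Mahler functions (see also
\cite{Estienne}).  As in the criterion of Anderson, Brownawell, and
Papanikolas \cite{ABP}, we lift a relation among values to a relation among
functions.  Here the relation is only approximate, and we lift it by
differentiating it.  The use of derivatives in Diophantine approximation over
function fields goes back to Kolchin and Osgood \cite{Osgood}.

\section{Preliminaries on hyperderivatives and Mahler functions}
\label{S:prelims}

We write $\cL(\fD)$ for the Riemann--Roch space of a divisor $\fD$, and
$\ell(\fD)$ for its dimension.  Over a perfect field of constants, the genus
of a function field is unchanged by constant and by purely inseparable
extensions, and if $E/E'$ is purely inseparable of degree $p^e$, then
$E'=E^{p^e}$.  Castelnuovo's inequality states that if $E=E_1E_2$, where
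$E_i$ has genus $g_i$ and index $n_i$ in $E$, and all three fields have
constant field $\oF$, then $E$ has genus at most
\begin{equation}\label{E:Castelnuovo}
  n_1g_1+n_2g_2+(n_1-1)(n_2-1).
\end{equation}
See \cite[\S\S3.6, 3.10, 3.11]{Stichtenoth}.  Hence, if $E$ is as in
Theorem~\ref{T:Main}, its compositum with a fixed finite extension of $K$ has
separable degree $O(\delta)$ and genus $O(g+\delta)$.  We may therefore
always replace $E$ by such a compositum.

Let $E$ be a function field of genus $g$ over $\oF$, with separating element
$u$.  There is a unique $\oF$-algebra homomorphism
\[
  E\to\power{E}{\eps},\qquad
  y\mapsto\widetilde y=\sum_{j\geq0}\partial_j(y)\eps^j,
\]
with $\partial_0y=y$ and $\widetilde u=u+\eps$.  We call $\widetilde y$ the
Taylor series of $y$.  The hyperderivatives $\partial_j$ extend continuously
to each completion $E_w$.

\begin{lemma}\label{L:hyper}
Let $\fS$ be an effective divisor, and let $\fR=4(du)_0+3(u)_\infty+2\fS$,
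where the subscripts denote divisors of zeros and poles.  Then
$\deg\fR=O(g+\deg(u)_\infty+\deg\fS)$.  If $w$ occurs in $\fR$ with
multiplicity $\fR_w>0$, then
\[
  \ord_w(\partial_jy)\geq\ord_w(y)-j\fR_w,\qquad y\in E_w.
\]
If $\fD$ is supported on the support of $\fR$, then
$\partial_j\cL(\fD)\subseteq\cL(\fD+j\fR)$.
\end{lemma}

\begin{proof}
The first claim holds because $\deg(du)_0\leq2g-2+2\deg(u)_\infty$.  Let $s$
be a uniformizer at $w$, and put $a=\ord_w(du)$ and $b=\min(0,\ord_wu)$.
Then $\widetilde y=y(s(1+Y))$, where $Y$ is determined by
\[
  \eps=u(s(1+Y))-u(s)=\sum_{i\geq1}c_iY^i,\qquad
  \ord_wc_1=a+1,\quad\ord_wc_i\geq b.
\]
After the substitutions $Y=s^{a+1-b}Y'$ and $\eps=s^{2a+2-b}\eps'$, this
equation has integral coefficients and its linear coefficient is a unit.
Thus $\widetilde y\in y\,\power{\cO_w}{\eps'}$.  This gives the inequality,
since $2a+2-b\leq\fR_w$ when $\fR_w>0$.  At all other places $u-u(w)$ is a
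uniformizer, so $\partial_j\cO_w\subseteq\cO_w$.
\end{proof}

Now let $k\subseteq\oK$ be a finite extension of $K$, with constant field
$\FF$ of cardinality $Q=q^s$, whose closure in $\KK$ is $\laurent{\FF}{u}$
for some $u\in k$.  Let $v$ be the valuation of $\KK$ with $v(u)=1$.
Replacing $u$ by a variable $z$ gives an embedding
$\iota:k\to\laurent{\FF}{z}$.  We let $\cR\subseteq\laurent{k}{z}$ be the
$k$-span of $\iota(k)$ and $\cK$ its fraction field.  The endomorphism
$\sigma f(z)=f(z^Q)$ of $\laurent{k}{z}$ preserves $\cK$ and has fixed
field~$k$.

Elements of $\cR$ converge for $0<|z|<1$, and $a\,\iota(b)$ takes the value
$ab^{Q^N}$ at
\[
  z_N:=u^{Q^N}.
\]
If $\rho\in\cK$ has lowest term $cz^m$, then $\rho_N:=\rho(z_N)$ is defined
for large $N$ and is asymptotic to $cz_N^m$.  We call a sequence
\emph{rational} if it agrees with some $(\rho_N)$ for large $N$.

Let $E\subseteq\oK$ be a finite extension of $\kappa:=k\oF$, of genus $g$.
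Let $\fv$ be its place induced by $\KK$, with normalized valuation $\ord$ and
completion $\laurent{\oF}{\varpi}$.  Replacing $\varpi$ by a variable $z'$
gives $\iota:E\to\laurent{\oF}{z'}$, and we embed $\laurent{k}{z}$ in
$\laurent{\kappa}{z'}$ by $z=\iota(u)$.  We also write $\ord$ for the order
in $z'$.  We extend $\sigma$ so that it fixes $k$ and raises $z'$ and the
elements of $\oF$ to the $Q$-th power.  Then $\sigma\iota(c)=\iota(c^Q)$ and
$\ord\sigma f=Q\ord f$.

The next result is a multiplicity estimate of the kind proved by Nishioka
\cite[Ch.~4]{Nishioka}.  We need it uniformly in $E$, and we prove it by
counting orders of vanishing.

\begin{proposition}\label{P:mult}
Let $G=(G_0,\dots,G_r)^{\mathrm{tr}}$ have entries in $\power{\kappa}{z'}$,
with $G_0$ a unit and $G_1/G_0,\dots,G_r/G_0$ algebraically independent over
$\cK$.  Let $\fD_0$ be an effective divisor of $E$, prime to $\fv$, of degree
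$L_0\geq\max(4g,2)$.  Suppose that $\sigma G$ is a unit multiple of
$\Phi'G$, where the matrix $\Phi'$ has entries in the $\kappa$-span of
$\iota\cL(\fD_0)$.  Then every nonzero element of the $\kappa$-span of
\[
  \{\iota(c)G^\nu : c\in\cL(M\fD_0),\ |\nu|=M\},\qquad M\geq1,
\]
has order at most $BL_0M^{r+1}$, where $B$ depends only on $Q$ and $r$.
\end{proposition}

\begin{proof}
Intervals in this proof are intervals of integers.  Let $\cS(L,M)$ be the set
of orders of nonzero elements in the $\kappa$-span of the $\iota(c)G^\nu$
with $c\in\cL(L\fD_0)$ and $|\nu|=M$.  Its cardinality is the dimension
$\ell(L\fD_0)\binom{M+r}{r}$ of that span.  So for $L,M\geq1$,
\begin{equation}\label{E:count}
  \#\cS(L,M)\leq2LL_0(2M)^r,\qquad
  T(M):=\max\cS(M,M)\geq\frac{L_0M^{r+1}}{2\,r!}.
\end{equation}
These sets increase with $L$ and $M$, and
$\cS(L,M)+\cS(L',M')\subseteq\cS(L+L',M+M')$.  By Riemann--Roch, $\cS(1,0)$
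contains $[0,L_0/2]$.  Applying $\sigma$ gives
$Q\cdot\cS(L,M)\subseteq\cS(QL+M,M)$, and hence
$Q^i\cdot\cS(M,M)\subseteq\cS(2Q^iM,M)$.

Suppose that $[0,I)\subseteq\cS(M,M)$ for an integer $I\geq 1$, and let
$j\geq1$.  Then $[0,Q^jI)\subseteq\cS(3Q^jM,M)$.  For $0\leq a<Q^j$,
expanding $a$ in base $Q$ shows that $aT(M)\in\cS(2Q^jM,(Q-1)jM)$.  The sums
of these numbers give at least $Q^j\min(T(M),Q^jI)$ elements of
$\cS(5Q^jM,QjM)$.  Therefore
\begin{equation}\label{E:min}
  \min\bigl(T(M),Q^jI\bigr)\leq BL_0M^{r+1},\qquad B:=10(2Qj)^r.
\end{equation}
Put $B'=2^{r+2}r!\,B$, and fix $j$ so that $Q^j>2\,r!\,(4B')^{r+1}B$.  This
is possible because the right side is a polynomial in $j$.

We prove that $T(M)\leq BL_0M^{r+1}$ by induction on $M$.  By \eqref{E:min}
it suffices to show that we can take $I\geq L_0(M/4B')^{r+1}/(2\,r!)$.  If
$M<2B'$, this follows from $[0,L_0/2]\subseteq\cS(1,0)$.  Otherwise choose
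$i$ with $2^{i+1}B'\leq M<2^{i+2}B'$.  By induction and \eqref{E:count}, we
have $T(2^{m+1})\leq B'T(2^m)$ for $m<i$, and
$[0,T(1)]\subseteq\cS(B',0)$.  Successive division writes each integer in
$[0,T(2^i)]$ as $a+\sum_{m\leq i}a_mT(2^m)$, with $0\leq a<T(1)$ and
$0\leq a_m\leq B'$.  So $[0,T(2^i)]\subseteq\cS(M,M)$, and \eqref{E:count}
gives the required bound on $I$.
\end{proof}

\section{Lower bounds for values of Mahler functions}\label{S:Mahler}

\begin{theorem}\label{T:Mahler}
Let $F_1,\dots,F_r\in\power{k}{z}$, with $r\geq1$, be algebraically
independent over $\cK$, and suppose that
\[
  F_m=a_m\,\sigma F_m+b_m,\qquad a_m-1,\ b_m\in\cK\cap z\power{k}{z}.
\]
Then the $F_m$ converge near $0$.  For each sufficiently large $i_0$ there is
a constant $C$ such that $\bx=(F_m(z_{i_0}))_m$ satisfies \eqref{E:Main} for
all $E$ and all nonzero $P$.  In particular, the coordinates of $\bx$ are
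algebraically independent over $\oK$.
\end{theorem}

\begin{proof}
Implied constants depend only on $k$, the $F_m$, and $i_0$.

\emph{Step 1: clearing denominators.}  Choose a common denominator
$b\in\cR\cap(1+z\power{k}{z})$ of the $a_m$ and $b_m$, and put
$G=\bigl(\prod_{i\geq0}\sigma^ib\bigr)(1,F_1,\dots,F_r)^{\mathrm{tr}}$.  Then
\[
  G=\Phi\,\sigma G,
\]
where $\Phi$ has entries in $\cR$ and is the identity modulo $z$.  Write each
entry as a sum of terms $a\,\iota(a')$ with the $a$ linearly independent over
$\FF$; then $v(a')\geq0$.  Fix an effective divisor $\Delta$ of $k$ such that
$\cL(\Delta)$ contains $u^{\pm1}$, the entries of $G(0)$, and all these $a$
and $a'$.  Let $\Delta'\neq0$ be the part of $\Delta$ prime to $v$.

For $j\geq1$, the coefficient of $z^j$ in $G$ is obtained from those of index
at most $j/Q$ by matrices over $\cL(\Delta)$.  By induction, for $|\nu|=M$,
\begin{equation}\label{E:growth}
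  G^\nu=\sum_jG_{\nu j}z^j,\qquad
  G_{\nu j}\in\cL\bigl(O(M\log(j+2))\Delta\bigr).
\end{equation}
So $G$ converges for $|z|<1$.  We take $i_0$ so large that $G_0$ and
$\det\Phi$ do not vanish at $z_i$ for $i\geq i_0$, and we put
$\bg=G(z_{i_0})$.

\emph{Step 2: reductions.}  Replace $E$ by $E\kappa$, and let $p^e$ be its
inseparable degree over $\kappa$.  The polar divisor of $P$ now has degree
$h=O(p^e\delta h(P))$.  By Riemann--Roch, after multiplying $P$ by a nonzero
element of $\cL((h+g)\fv)$ we may assume that its coefficients lie in
$\cL((h+g)\fv)$.  This lowers $\ord P(\bx)$ by at most $h+g$.

If $e>0$, use the separating element $u'=u^{1/p^e}$ of $E$.  The
hyperderivative of order $p^e-1$ in $u'$ is linear over $p^e$-th powers, and
it takes values in $p^e$-th powers.  For some $0\leq i<p^e$, applying it to
the coefficients of $u'^iP$ gives a nonzero polynomial $P'$ over $E^{p^e}$.
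The coordinates of $\bx$ are $p^e$-th powers in $E_\fv$, so $P'(\bx)$ is the
hyperderivative of $u'^iP(\bx)$.  Apply Lemma~\ref{L:hyper} with $\fS=\fv$,
and divide degrees and orders by $p^e$.  We find that the polar divisor of
$P'$ on $E^{p^e}$ has degree $O(\delta h(P)+g+\delta)$, and that our two
operations lower $v(P(\bx))$ by $O(\delta h(P)+g+\delta)$.

We may therefore assume that $E/\kappa$ is separable of degree $\delta$ and,
normalizing again, that $P$ has coefficients in $\cL((h+g)\fv)$.  Homogenize
$P$ to degree $D$, and put $y=P(\bg)$.  Since $1\leq\ord u\leq\delta$, it
suffices to prove that
\begin{equation}\label{E:goal}
  \ord y=O\Bigl(D^r\bigl(h+D\log(2\delta D)(g+\delta\log(2D))\bigr)\Bigr).
\end{equation}

Let $\lambda$ be a large integer.  Implied constants will not depend on it
until the last line of the proof.  Set
\[
  M=\lambda^2D,\quad\eta=M\lceil\log(2\delta M)\rceil,\quad J=\lambda\eta,
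  \quad H=h+J\bigl(g+\delta\log(2M)\bigr).
\]
Since $H\geq\delta M$, we can choose $l\geq i_0$ with
$H\leq\delta MQ^l=O(H)$.  Let $\Delta_E$ and $\Delta'_E$ be the pullbacks of
$\Delta$ and $\Delta'$ to $E$.  Let $\fR$ be the divisor of
Lemma~\ref{L:hyper} for $u$ and $\fS=\Delta_E$.  It contains $\fv$ and has
degree $O(g+\delta)$.

\emph{Step 3: comparing two Taylor series.}  If
$f=\sum f_jz^j\in\power{k}{z}$ converges for $|z|<1$, put
$f^{[i]}=\sum\widetilde{f_j}\,z_i^j$.  This defines a ring homomorphism, and
$(\sigma f)^{[i]}=f^{[i+1]}$.  Because $\widetilde{z_i}=z_i+\eps^{Q^i}$, the
series $f^{[i]}$ is congruent modulo $\eps^{Q^i}$ to the Taylor series of the
number $f(z_i)$.  Let $\Phi_i$ be the Taylor series of $\Phi(z_i)$, and for
$i\geq l$ put
\[
  \Theta_i=\Phi^{[l]}\cdots\Phi^{[i-1]}(\Phi_{i_0}\cdots\Phi_{i-1})^{-1},
  \qquad e_i=\det(\Phi_{i_0}\cdots\Phi_{i-1}).
\]
Taking $\Theta=\Theta_i$ for some $i$ with $Q^i\geq J$, the functional
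equation gives
\begin{equation}\label{E:compare}
  G^{[l]}\equiv\Theta\,\widetilde{\bg}\pmod{\eps^J}.
\end{equation}

Let $\cW(n)$ be the space of series $\sum c_j\eps^j$ with
$c_j\in\cL(n\Delta_E+j\fR)$.  We have $\cW(n)\cW(n')\subseteq\cW(n+n')$, and
by Lemma~\ref{L:hyper} the entries of $\Phi^{[i]}$ and $\Phi_i$ lie in
$\cW(2Q^i)$.  Thus $e_l$ and the entries of $e_l\Theta_l$ lie in
$\cW(O(Q^l))$.  Moreover,
\[
  \Theta_{i+1}-\Theta_i=\Phi^{[l]}\cdots\Phi^{[i-1]}
  \bigl(\Phi^{[i]}-\Phi_i\bigr)(\Phi_{i_0}\cdots\Phi_i)^{-1}
\]
is divisible by $\eps^{Q^i}$, and $e_{i+1}$ and the entries of
$e_{i+1}(\Theta_{i+1}-\Theta_i)$ lie in $\cW(O(Q^i))$.

Write $\Theta$ as $\Theta_l$ plus the sum of these differences, and expand a
product of $M$ entries of $\Theta$.  A term that survives modulo $\eps^J$ has
at most $m_i=\min(M,\lfloor J/Q^i\rfloor)$ factors from the $i$-th
difference, and $\sum_im_iQ^i=O(J\log(2M))$.  The product
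$e_l^M\prod_{i\geq l}e_{i+1}^{m_i}$ is the Taylor series of an element
$e_*\in k^\times$.  We conclude that there is an integer
\[
  n=O\bigl(MQ^l+J\log(2M)\bigr)=O(H/\delta)
\]
such that $e_*\in\cL(n\Delta)$, and such that
$\widetilde{e_*}\,(u+\eps)^a$ times any product of $M$ entries of $\Theta$
lies in $\cW(n)$ modulo $\eps^J$, for $0\leq a<\eta$.

\emph{Step 4: the auxiliary function.}  Put
\[
  \fE=(h+g)\fv+n\Delta_E+J\fR,\qquad\fD_0=\lambda^2Q^l\Delta'_E,\qquad
  \fD=M\fD_0.
\]
Then $\deg\fE=O(H)$ and $\lambda^2H\leq\deg\fD=O(\lambda^2H)$.  Since
$H\geq Mg$, we also have $\deg\fD_0\geq4g$ and $\ell(\fD)\geq\lambda^2H/2$.
Let $\widetilde P$ be obtained by replacing each coefficient of $P$ by its
Taylor series.  We look for $c_{a\nu}\in\cL(\fD)$, not all zero, with
\begin{equation}\label{E:Siegel}
  \widetilde{e_*}\sum_{0\leq a<\eta}\ \sum_{|\nu|=M}
  c_{a\nu}(u+\eps)^a(\Theta\mathbf{X})^\nu
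  \equiv\widetilde P(\mathbf{X})R(\mathbf{X})\pmod{\eps^J},
\end{equation}
where $R$ is a form of degree $M-D$ with coefficients in $\cL(\fD)[\eps]$.
Both sides lie in the space of forms of degree $M$ with coefficients in
$\cL(\fD+\fE)[\eps]$ modulo $\eps^J$.  Multiplication by $\widetilde P$ is
injective modulo $\eps^J$.  So, with $n_M=\binom{M+r}{r}$, the possible right
sides form a subspace of codimension
\begin{align*}
  J\bigl(\ell(\fD+\fE)n_M-\ell(\fD)n_{M-D}\bigr)
  &\leq Jn_M\bigl(\deg\fE+r\lambda^{-2}\ell(\fD)\bigr)\\
  &=O(\lambda^{-1})\,\eta n_M\ell(\fD)
\end{align*}
over $\oF$.  There are $\eta n_M\ell(\fD)$ unknowns, so a solution exists for
large $\lambda$.  Define
\[
  f=\sum_{a,\nu}u^a\,\iota(c_{a\nu})\,(\sigma^lG)^\nu,\qquad
  \sum_jy_j\eps^j=\sum_{a,\nu}c_{a\nu}(u+\eps)^a(G^{[l]})^\nu,
\]
where $u^a$ in the first sum belongs to the coefficient field $\kappa$.

The vector $\sigma^lG$ is obtained from $G$ by an invertible matrix over
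$\cK$, so $f\neq0$ by algebraic independence.  Once $\lambda^2\geq r$,
Proposition~\ref{P:mult} applies to $\sigma^lG$ and $\fD_0$, with $\Phi'$ the
adjugate of $\sigma^l\Phi$.  It gives
\begin{equation}\label{E:ordf}
  \ord f=O(\lambda^2HM^r).
\end{equation}
Next substitute $\mathbf{X}=\widetilde\bg$ in \eqref{E:Siegel}.  By
\eqref{E:compare}, $\sum y_j\eps^j$ is congruent modulo $\eps^J$ to
$R(\widetilde\bg)$ times the Taylor series of $y/e_*$.  The coefficients of
$R$ are integral at $\fv$, and $\ord e_*$, $M\ord u$, and $J\fR_\fv$ are
$O(H)$.  By Lemma~\ref{L:hyper},
\begin{equation}\label{E:small}
  \ord y_j\geq\ord y-O(H),\qquad0\leq j<J.
\end{equation}

\emph{Step 5: one of the $y_j$ is not too small.}  Put
$W=\lambda^3\delta M^{r+1}$, so that $WQ^l\geq\lambda^3HM^r$.  In the
definitions of $f$ and the $y_j$, discard the terms of each $G^\nu$ of degree
at least $W$ in $z$, and call the results $f^\circ$ and $y_j^\circ$.  For
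$m\geq W$ and $\lambda$ large, \eqref{E:growth} gives
$v(G_{\nu m})\geq-m/2$.  The operators $u^j\partial_j$ do not lower
valuations on $\laurent{\FF}{u}$.  Hence $f-f^\circ$ and all
$u^j(y_j-y_j^\circ)$ have order at least
\begin{equation}\label{E:tail}
  \tfrac12\lambda^3HM^r\ord u.
\end{equation}
In particular $\ord f^\circ=\ord f$ for large $\lambda$, by \eqref{E:ordf}.

Since $\lambda\leq M$, we have $M\log(W+2)=O(\eta)$.  So by \eqref{E:growth},
\[
  f^\circ=\sum_\mu w_\mu\,\iota(c_\mu),\qquad
  y_j^\circ=\sum_\mu\partial_j(w_\mu)\,c_\mu,\qquad c_\mu\in E,
\]
where the $w_\mu$ form an $\FF$-basis of a space
$\cL(O(\eta)\Delta)\subseteq k$.  Here $\min_\mu\ord c_\mu=\ord f$.  We can
choose $w_\mu\in u^{v_\mu}(1+u\power{\FF}{u})$ with distinct integers
$v_\mu=O(\eta)$.  For large $\lambda$ these integers differ by less than $J$,
so the series $(1+Y)^{v_\mu}$ are linearly independent modulo $Y^J$.  Thus
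the matrix $(u^{j-v_\mu}\partial_jw_\mu)_{j<J,\,\mu}$ is integral, and its
reduction, whose entries are $\binom{v_\mu}{j}$, has independent columns.  It
follows that
\[
  \min_{j<J}\ord(u^jy_j^\circ)=\min_\mu\ord(u^{v_\mu}c_\mu)
  \leq\ord f+O(\eta\ord u).
\]
For large $\lambda$ this is less than \eqref{E:tail}, so the same bound holds
for the $y_j$.  Combining it with \eqref{E:ordf} and \eqref{E:small} gives
$\ord y=O(\lambda^2HM^r)$.  Fixing $\lambda$, we obtain \eqref{E:goal}.
\end{proof}

\section{Interpolation formulas and the proof of Theorem~\ref{T:Main}}
\label{S:interp}

To apply Theorem~\ref{T:Mahler} we interpolate the partial sums
\[
  S(d;n,\varphi)=\sum_{\deg\fa<d}\frac{\varphi(\fa)}{[\fa]^n}.
\]
For Carlitz zeta values this was done by Anderson and Thakur \cite{AT}.  On a
general curve we use shtuka functions and residues, following ideas of Thakur
\cite{Thakur} and Anderson \cite{And94}.

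If $\langle x\rangle=1$, then $x\in U$, because $1$ is the only unit of $A$
congruent to $1$ modulo $\fm$.  So there is a character $\chi_0$ of $\Cl$
with $\chi_0(\langle x\rangle)=\sgn(x)^{-1}$.  Each pair $(n,\chi_0^n)$ is
critical.  Fix a uniformizer $t\in K$ at $\infty$ and $e\geq1$ such that $U$
contains $t^e$ and $1+t^e\cO_\infty$.  Identify ideals with divisors, and put
$\fn=\fm+e\infty$.  Fix a multiple $s_0$ of $ed_\infty$ such that all
geometric points of $\fn$ are rational over $\FF_{q^{s_0}}$.

Let $\xi\in X(K)$ be the generic point, and let $\overline\infty$ be a
geometric point over $\infty$.  A superscript $(j)$ denotes the
$q^j$-Frobenius twist on $X_{\oK}$.  Frobenius minus the identity is an
isogeny of the Jacobian, so there are a divisor $V$ and a function $f$ on
$X_{\oK}$ with
\[
  \dv f=V^{(1)}-V+\xi-\overline\infty.
\]
Let $y$ be a geometric point of $\fn$, with local parameter $t_y\in K$.  The
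function $\prod_{j<s_0}f^{(j)}$, multiplied by $t^{s_0/d_\infty}$ if $y$ lies
over $\infty$, is a unit at $y$.  Solving for one coefficient at a time, we
write it as $\mu_y^{(s_0)}/\mu_y$ with $\mu_y\in\power{\oK}{t_y}^\times$.

We now choose the field $k$ of \S\ref{S:prelims}.  It is a finite normal
extension of $K$ containing $\FF_{q^{s_0}}$, all $[\fa]$, the values of all
characters of $\Cl$, and the class field of $\Cl$.  We also require $f$, the
points of $V$, and the $\mu_y$ modulo $\fn$ to be defined over $k$.  After a
constant extension, its constant field $\FF=\FF_{q^s}$ is its residue field
at $v$.  Put
\[
  d_N=\deg\fn+g_X+sN,\qquad\Lambda_N=S(d_N;1,\chi_0),
\]
and note that $|\Lambda_N|=1$.

\begin{proposition}\label{P:interp}
For $n\geq1$ and $\varphi:\Cl\to k$, the sequence
\[
  \bigl(S(d_{N+1};n,\varphi)-S(d_N;n,\varphi)\bigr)/\Lambda_N^n
\]
is rational.  If $(n,\varphi)$ is critical, then
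$S(d_N;n,\varphi)/\Lambda_N^n$ is rational.
\end{proposition}

\begin{proof}
Let $\fb$ run through integral representatives of
$\Cl/\langle K_\infty^\times\rangle$.  Each integral ideal prime to $\fm$ is
uniquely $a\fb$ with $a\in1+\fm\fb^{-1}$, and it contributes
$[\fb]^{-n}\varphi(\langle a\rangle\fb)\sgn(a)^na^{-n}$.  Let
$\vartheta=t^{-s/d_\infty}\in U$.  The numerators in the statement are then
linear combinations, with coefficients in $k$ independent of $N$, of sums
\[
  Z_N(n)=\sum_aa^{-n},\qquad
  a\in(1+\fm\fb^{-1})\cap\vartheta^N(\beta+t^{-m}\cO_\infty).
\]
For the first numerator, the balls $\beta+t^{-m}\cO_\infty$ are the cosets
$\beta(1+t^e\cO_\infty)$ with $\beta\in K^\times$ and
$d_0\leq\deg\beta+\deg\fb<d_1$.  For the second, $\beta=0$ and $m$ is maximal
with $md_\infty+\deg\fb<d_0$.  In both cases $\fD=\fb-\fm+m\infty$ has degree
at least $g_X$.  Put $m_0=\deg\fD+1-g_X$ and
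$\fD_N=\fD+(sN/d_\infty)\infty$.  For large $N$, the sum $Z_N(n)$ runs over a
coset $x_N+\cL(\fD_N)$, and $\ell(\fD_N)=sN+m_0$.

On $X_\cK$, the divisor
$\fD+\iota V-V-\sum_{j=0}^{m_0}\iota\xi^{(j)}$ has degree $g_X-2$.  By
Riemann--Roch it is bounded above by the divisor of a nonzero differential
$\omega'$.  This statement involves finitely many elements of $\cK$, so for
large $N$ it specializes at $z=z_N$ to a statement about a nonzero
differential $\omega'_N$ on $X_k$, with $\iota$ replaced by the twist $(sN)$.
Each Laurent coefficient of $\omega'_N$ at a fixed point of $X(k)$ is a
rational sequence.  Put
\[
  \Psi_N=\prod_{j<sN}f^{(j)},\qquad\omega_N=\omega'_N/\Psi_N,\qquad
  c_{jN}=\Res_{\xi^{(j)}}\omega_N.
\]
Then $\dv\omega_N\geq\fD_N-\sum_{j=0}^{sN+m_0}\xi^{(j)}$.  The polynomial
$e_N(Y)=\sum_jc_{jN}Y^{q^j}$ is nonzero, since $\deg\fD_N>2g_X-2$.  It has
degree at most $\#\cL(\fD_N)$, and it vanishes on $\cL(\fD_N)$ by the residue
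theorem.  Taking its logarithmic derivative gives
\begin{equation}\label{E:gen}
  \sum_{n\geq1}Z_N(n)Y^{n-1}=\frac{c_{0N}}{e_N(x_N)-e_N(Y)}.
\end{equation}

The residue theorem also gives
$e_N(x_N)=-\sum_{y\in\fn}\Res_y(x_N\omega_N)$.  In these residues we may
replace $x_N$ by $1$ over $\fm$, and by $\vartheta^N\beta$ over $\infty$.
They become the residues of $\omega'_N\mu_y/\mu_y^{(sN)}$ and of
$\beta\omega'_N\mu_y/\mu_y^{(sN)}$, whose poles are bounded by $\fn$.  Hence
$e_N(x_N)$ is rational.

The twists of $\xi$ are distinct, so there is $i_1$ such that $f^{(i)}$ is a
unit at $\xi$ for all $i\geq i_1$.  Put
$\ell_N=\prod_{i_1\leq i<sN}f^{(i)}(\xi)$.  For fixed $j$ and large $N$, the
order of $\Psi_N$ at $\xi^{(j)}$ does not depend on $N$, and its leading
coefficient there is a constant multiple of
\[
  \prod_{i_1+j\leq i<sN}f^{(i)}(\xi^{(j)})
  =\ell_N^{q^j}\Big/\prod_{0\leq i<j}f^{(sN+i)}(\xi^{(j)}).
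\]
The factors in the last product are the values at $z_N$ of the nonzero
elements $(\iota f^{(i)})(\xi^{(j)})$ of $\cK$.  As $\omega_N$ has at most a
simple pole at $\xi^{(j)}$, the sequence $\ell_N^{q^j}c_{jN}$ is rational.
Replacing $Y$ by $\ell_NY$ in \eqref{E:gen} now shows that $\ell_N^nZ_N(n)$
is rational.  In particular $\ell_N\Lambda_N$ is rational, and the
proposition follows.
\end{proof}

The second statement of the proposition has a converse, which we prove by
examining poles at primes of large degree.\begin{lemma}\label{L:converse}
No positive power of $(\Lambda_N)$ is rational.  If $\varphi:\Cl\to k$ and
$(S(d_N;n,\varphi)-c)/\Lambda_N^n$ is rational for some $c\in k$, then
$(n,\varphi)$ is critical.
\end{lemma}

\begin{proof}
Let $\rho=\sum a_i\iota(b_i)/\sum a_i\iota(b'_i)\in\cK$, with the $a_i$
linearly independent over $\FF$.  For $\gamma\in\Aut(k/K)$, let $d$ run
through the positive integers for which $b\mapsto\gamma(b)^{q^d}$ is the
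identity on $\FF$, and put
\[
  \rho(\gamma,d)=\sum a_i\gamma(b_i)^{q^d}\Big/\sum a_i\gamma(b'_i)^{q^d}.
\]
If $b$ is integral at $v\circ\gamma$, then $\gamma(b)^{q^d}$ tends to its
residue in $\FF$ at that place.  Dividing the $b'_i$ by one of least
valuation, we see that the denominator is nonzero for large $d$.  Treating
the $b_i$ and $b'_i$ together, we see that $\rho(\gamma,d)$ has a limit in
$\mathbb{P}^1(k)$ that depends only on $v\circ\gamma$.

Fix a large $d$.  By the Chebotarev density theorem \cite[Ch.~9]{Rosen},
applied to the separable part of $k/K$, there are infinitely many primes
$\fP$ of $k$, lying over primes $\wp$ of $A$, such that
$\gamma(b)\equiv b^{q^{\deg\wp}}\pmod\fP$ for all $\fP$-integral $b$.  Then
$d+\deg\wp=sN$ for some $N$.  Let $\overline\gamma\in\Cl$ be the image of
$\gamma$, and put $\varphi_\gamma(c)=\varphi(\overline\gamma c)$.  For all
but finitely many of these primes, $\wp$ has class $\overline\gamma$ and
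\begin{equation}\label{E:cong}
  \rho_N\equiv\rho(\gamma,d),\qquad
  [\wp]^nS(d_N;n,\varphi)\equiv S(d_0+d;n,\varphi_\gamma)\pmod\fP,
\end{equation}
all terms being $\fP$-integral.  For the second congruence, note that the
ideals of degree less than $d_N$ that are divisible by $\wp$ are the $\wp\fa$
with $\deg\fa<d_0+d$, and that these $\fa$ are prime to $\wp$.  Thus $\rho_N$
is integral at almost all such $\fP$, while $\Lambda_N$ is not.  This proves
the first claim.

For the second, Proposition~\ref{P:interp} lets us write
$S(d_N;n,\varphi)=c+\rho_NS(d_N;n,\chi_0^n)$.  Applying \eqref{E:cong} at
infinitely many $\fP$ gives the equality
\[
  S(d_0+d;n,\varphi_\gamma)
  =\rho(\gamma,d)\,\chi_0(\overline\gamma)^nS(d_0+d;n,\chi_0^n).
\]
Letting $d\to\infty$, we find that
$\chi_0(\overline\gamma)^{-n}L(n,\varphi_\gamma)$ depends only on
$v\circ\gamma$.  By class field theory, $\Aut(k/K)$ maps onto $\Cl$, and the
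decomposition group of $v$ maps onto $\langle K_\infty^\times\rangle$.  Hence
$(n,T\varphi)$ is critical, where
$(T\varphi)(c)=\sum_\fa[\fa]^{-n}\varphi(\fa c)$.  The operator $T$ commutes
with translations, and it is invertible because $T-1$ has norm less than $1$.
So $(n,\varphi)$ is critical.
\end{proof}

Now take pairs $(n_i,\varphi_i)$, $1\leq i\leq m$, with $p\nmid n_i$ and
$\varphi_i:\Cl\to k$.  We call them \emph{independent} if, for each $n$, no
nontrivial $\oK$-linear combination $\varphi$ of the $\varphi_i$ with $n_i=n$
makes $(n,\varphi)$ critical.  By Proposition~\ref{P:interp} there are
$\alpha,\beta_i\in\cK$ with
\[
  \alpha(z_N)=\frac{\Lambda_{N+1}}{\Lambda_N},\qquad
  \beta_i(z_N)=
  \frac{S(d_{N+1};n_i,\varphi_i)-S(d_N;n_i,\varphi_i)}{\Lambda_N^{n_i}}.
\]
These values tend to $1$ and $0$, so $\alpha-1$ and $\beta_i$ lie in
$z\power{k}{z}$.  Define $\Pi\in1+z\power{k}{z}$ and $F_i\in z\power{k}{z}$
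by
\[
  \Pi=\alpha\,\sigma\Pi,\qquad F_i=\alpha^{n_i}\sigma F_i+\beta_i.
\]
They converge near $0$, and iterating these equations shows that for large
$N$,
\begin{equation}\label{E:values}
  \Pi(z_N)=\frac{L(1,\chi_0)}{\Lambda_N},\qquad
  F_i(z_N)=\frac{L(n_i,\varphi_i)-S(d_N;n_i,\varphi_i)}{\Lambda_N^{n_i}}.
\end{equation}
The following argument is of Ostrowski--Kolchin type.  The hypothesis
$p\nmid n_i$ plays the same role as in \cite{CY}.

\begin{proposition}\label{P:indep}
If the pairs $(n_i,\varphi_i)$ are independent, then $\Pi,F_1,\dots,F_m$ are
algebraically independent over $\cK$.
\end{proposition}

\begin{proof}
Suppose that $\Pi$ is algebraic of degree $n$, and let $\rho$ be the constant
term of its minimal polynomial.  Applying $\sigma$ gives
$\rho=\alpha^n\sigma\rho$.  So $\rho_N\Lambda_N^n$ is eventually a nonzero
constant, contrary to Lemma~\ref{L:converse}.

Put $Y_i=F_i/\Pi^{n_i}$, so that $\sigma Y_i=Y_i-\beta_i\Pi^{-n_i}$.  Suppose
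that the $Y_i$ are algebraically dependent over $\cK(\Pi)$, and pass to a
minimal dependent subset.  Its ideal of relations has a generator
$P(\mathbf{X})$ in which some monomial of top degree has coefficient $1$.
Extend $\sigma$ to $\laurent{k}{z}[\mathbf{X}]$ by
$\sigma X_i=X_i-\beta_i\Pi^{-n_i}$.  Then $\sigma P$ is a relation of the
same degree, so $\sigma P=P$.  Since $\sigma$ fixes each $X_i-Y_i$, we have
$P=P_0(\mathbf{X}-\mathbf{Y})$, where $P_0$ has coefficients in $k$ and no
constant term.

Each partial hyperderivative of $P$ of positive order takes a value in $k$ at
$\mathbf{Y}$.  It has smaller degree than $P$, so it is constant.  Therefore
$P_0$ is additive, say $P_0=\sum c_{ij}X_i^{p^j}$, and
$R:=P_0(\mathbf{Y})=-P(0)$ lies in $\cK(\Pi)$.  We have
\[
  R-\sigma R=\sum_{i,j}c_{ij}\beta_i^{p^j}\Pi^{-n_ip^j}.
\]
Choose $n$ and $j$ such that $c_{ij}\neq0$ for some $i$ with $n_i=n$.  Expand
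$R$ as a formal Laurent series in $\Pi^{-1}$ over $\cK$, and let $\rho$ be
the coefficient of $\Pi^{-np^j}$.  As all the $n_i$ are prime to $p$,
\[
  \rho-\alpha^{np^j}\sigma\rho=\sum_{n_i=n}c_{ij}\beta_i^{p^j}.
\]
Evaluate at $z_N$ and multiply by $\Lambda_N^{np^j}$.  With
$\varphi=\sum_{n_i=n}c_{ij}\varphi_i^{p^j}$, we find that
$S(d_N;np^j,\varphi)+\rho_N\Lambda_N^{np^j}$ is eventually constant.  By
Lemma~\ref{L:converse}, $(np^j,\varphi)$ is critical.  Taking $p^j$-th roots
contradicts the independence of the pairs.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Each equivalence class of pairs contains exactly one pair with $p\nmid n$.
Let $(n_i,\chi_i)$ be these representatives for the noncritical classes
meeting $\Sigma$.  They are independent, by linear independence of
characters.  Let $\bx'$ consist of the values $F_i(z_N)$ for a fixed large
$N$, together with $\Pi(z_N)$ if $\Sigma$ contains a critical pair.  By
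Proposition~\ref{P:indep} and Theorem~\ref{T:Mahler}, the $r$ coordinates of
$\bx'$ are algebraically independent and satisfy \eqref{E:Main}.

If $(n,\chi)$ is critical, then $L(n,\chi)/L(1,\chi_0)^n$ has absolute value
$1$ and is the limit of a rational sequence, so it lies in $k^\times$.  By
\eqref{E:values}, the coordinates of $\bx$ are therefore polynomials over $k$
in $\bx'$, and those of $\bx'$ are algebraic over $\oK(\bx)$.  This gives the
transcendence degree.  Substituting these polynomials in $P$ yields a
polynomial over $Ek$ of degree $O(D)$ and height at most $h(P)+O(D)$.  It is
nonzero if $P(\bx)\neq0$, and \eqref{E:Main} for $\bx$ follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Main}]
For (a), we may assume that the coefficients of $P$ generate $E$.  The
extension $E\oF/K\oF$ is simple, so it has finitely many intermediate fields.
It is therefore generated by an $\oF$-linear combination of the coefficients.
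This function has at most $\delta h(P)$ poles, so \eqref{E:Castelnuovo} gives
$g\leq\delta(g_X+\delta h(P))$.  Now apply \eqref{E:Main}.

For (b), divide $P$ by its leading coefficient, which has absolute value at
least $1$.  The result has height at most $h$.  Heights of monic polynomials
add under multiplication, so we may assume that $P$ is monic and irreducible
over $K$, of degree $D$ and height $h$.  Write $P(Y)=P_0(Y^{p^e})$ with $P_0$
separable of degree $\delta$.  Let $a$ be a root of $P$ closest to $y$.  The
ultrametric inequality gives
\[
  |P(y)|\geq|y-a|^{p^e}\,|P_0'(a^{p^e})|.
\]
As an element of $K(a^{p^e})$, the function $a^{p^e}$ has a polar divisor of
degree $h$.  So $|P_0'(a^{p^e})|\geq q^{-2\delta h}$ by the product formula.
By \eqref{E:Castelnuovo} this field, and hence $K(a)$, has genus at most
$\delta(g_X+h)$.  Write $y=P_1(\bx)/P_2(\bx)$ with fixed polynomials over
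$\oK$, and apply \eqref{E:Main} to $P_1-aP_2$, which has height
$O(h/D+1)$.  We obtain $\log|y-a|\geq-O((h+1)\delta\log(2\delta))$.  Since
$D=p^e\delta$, this proves (b).
\end{proof}

\section{Examples}\label{S:examples}

We close with three illustrations, in which $A=\FF_q[\theta]$ and
$U=\ker(\sgn)$.  Then $\Cl=(A/\fm)^\times$, and $(n,\chi)$ is critical
exactly when $\chi(c)=c^n$ for all $c\in\FF_q^\times$.

\begin{example}
Let $\fm$ be prime of degree $d$, and let $\Sigma$ consist of all pairs
$(1,\chi)$.  Of the $q^d-1$ pairs, $(q^d-1)/(q-1)$ are critical, so
$r=(q^d-1)(q-2)/(q-1)+1$.  The same count applies to the other four rings of
\cite{LP}.  For $q=3$ and $\fm=(\theta^2+1)$, a case computed in
\cite[\S4]{LP}, we have $r=5$.

Let $E$ be the Carlitz cyclotomic field of a varying prime of degree $m$.  It
has degree $\delta=q^m-1$ and is tamely ramified at that prime and at
$\infty$ only, so $g\leq m\delta$.  For polynomials over $E$ of bounded
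degree with $P(\bx)\neq0$, Theorem~\ref{T:Main} gives
\[
  \log|P(\bx)|\geq-C\delta\bigl(h(P)+\log^2(2\delta)\bigr).
\]
If the coordinates of $\bx$ were algebraic, Liouville's inequality would give
$-C\delta(h(P)+1)$.
\end{example}

\begin{example}\label{X:sharp}
Choose $r$ algebraically independent coordinates of $\bx$.  They are units in
a fixed finite extension of $K_\infty$.  Let $E$ be any finite extension of
$K$ inside $K_\infty$, and let $\fD$ be an effective divisor of $E$ of degree
$m>2g$, prime to the place induced by $K_\infty$.  The polynomials of degree
at most $D$ in these $r$ variables, with coefficients in $\cL(\fD)$, form an
$\FF_q$-space of dimension at least $mD^r/(2\,r!)$.  By the pigeonhole
principle, one of them satisfies
\[
  \delta h(P)\leq m,\qquad-\infty<\log|P(\bx)|\leq-cmD^r+O(1),
\]
with $c>0$ independent of $E$, $m$, and $D$.  So the first term of
\eqref{E:Main} cannot be improved.

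For a single $L$-value $y$, the same argument gives a nonzero $P$ of degree
at most $D$, with coefficients in $A$ of degree at most $h$, such that
$\log|P(y)|\leq-c(h+1)D+O(h+1)$.  Thus Corollary~\ref{C:Main}(b) is optimal
up to its logarithm.
\end{example}

\begin{example}
Characters with values in $\oF^\times$ are trivial on the $p$-part of $\Cl$,
but Proposition~\ref{P:indep} allows arbitrary functions.  Take
$\fm=(\theta^m)$.  The values $L(1,\chi)$ have transcendence degree $q-1$ for
every $m$.  The functions $\varphi$ with $(1,\varphi)$ critical form a
subspace of dimension $q^{m-1}$ in a space of dimension $q^{m-1}(q-1)$.
Apply the proof of Theorem~\ref{T:Main} to a basis of a complement.  It shows
that the partial zeta values
\[
  \sum_{\substack{a\ \mathrm{monic}\\ a\equiv b\ (\mathrm{mod}\ \theta^m)}}
  \frac1a,\qquad b\in(A/\theta^m)^\times,
\]
generate a field of transcendence degree $r=q^{m-1}(q-2)+1$, and that they
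satisfy \eqref{E:Main} with this value of $r$.
\end{example}

\end{document}
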